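\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ha}{\mathcal{H}^{d-1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PJ}{PJ}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\title[Regularity for concave surface energies]{Density bounds and partial regularity
for minimizers of concave surface energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
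Two-sided density bounds and a partial regularity theorem are proved, in every dimension,
for pure jump functions minimizing energies such as
$\int_{J_u}|u^+-u^-|^\alpha\,d\mathcal H^{d-1}$, $0<\alpha<1$. Equivalently, the results
concern currents of codimension one with real multiplicities that minimize a concave mass.
No lower bound on the jump is assumed. The jump set is essentially closed and has locally
finite area. Outside a closed set of dimension less than $d-1$ it is an analytic minimal
hypersurface. The main tool is an inequality that bounds the area of the jump set by the
entropy of the distribution of the values of $u$.
\end{abstract}

\maketitle

\section{Introduction}

Energies depending on a multiplicity through a concave function go back to Gilbert's model
for communication networks~\cite{Gil} and are the basis of branched
transport~\cite{Xia03,BCM}. For surfaces they were studied by De Pauw and Hardt~\cite{DPH},
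as functionals lying between size and mass. They are also the mass of flat chains with
coefficients in the real line endowed with a concave norm~\cite{Whi99}. The model cases are
\begin{equation}\label{e:model}
\mathbf M_\alpha(T)=\int\theta^\alpha\,d\Ha\qquad\text{and}\qquad
\int_{J_u}|u^+-u^-|^\alpha\,d\Ha,\qquad 0<\alpha<1.
\end{equation}
Here $T$ is a rectifiable $(d-1)$-current in $\R^d$ with real multiplicity $\theta>0$, and
$u$ is a function of bounded variation whose derivative lives on its jump set $J_u$. Away
from its boundary, $T$ is locally the derivative of such a function, so the two energies in
\eqref{e:model} have the same local minimizers. The second one is also the surface part of
a cohesive fracture energy.

Lower semicontinuity and weak solutions for these energies are well understood, see
\cite{AFP,Whi99,CDMS,AX}. Regularity has been obtained in two situations. The first is that
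of one-dimensional currents, which corresponds to $d=2$ in \eqref{e:model}. There, under
suitable assumptions on the data, minimizers are locally finite graphs~\cite{Xia04,BCM,MS}.
The second is that in which the cost per unit area is bounded from below. This covers
integer multiplicities~\cite{DPH}, optimal partitions~\cite{CT,MT}, and finitely many
immiscible fluids~\cite{Whi96,Leo}. For general coefficient groups, De Pauw and
Z\"ust~\cite{DPZ} prove that regular points are dense in the support when the set of values
of the norm is discrete and closed. A positive lower bound is also a hypothesis of Allard's
theorem~\cite{All}, and of the closedness results for free discontinuity problems from
\cite{DGCL} to \cite{FLS,LSSV}.

For real multiplicities and $d\ge3$ none of these results applies, and the basic questions
have, to our knowledge, remained open: \emph{does the support of a minimizer have locally
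finite area, and is it smooth almost everywhere?} The obstacle is that interfaces with a
very small jump are almost free. Finite energy allows them to have infinite area and to be
dense. They are also invisible to the monotonicity formula, and to blow-up arguments based
on the energy, which only detect the largest jumps in a ball.

We answer both questions in the affirmative, in every dimension, for functionals
\begin{equation}\label{e:F}
\F(u,A):=\int_{J_u\cap A}\varphi(x,\nu_u)\,h(u^+-u^-)\,d\Ha .
\end{equation}
The weight $\varphi$ is merely measurable and bounded between two positive constants. The
function $h$ is concave and has non-standard sublinear growth: $h(t)/t^\beta$ is
nondecreasing and $h(t)/t^\alpha$ is nonincreasing, for some $0<\beta\le\alpha<1$.

In Theorem~\ref{t:density} we show that the \emph{unweighted} area of $J_u$ in a ball of
radius $r$ centered on $J_u$ is comparable to $r^{d-1}$. The constants depend neither on
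the energy of $u$ nor on the size of its jumps. In particular $J_u$ is essentially closed.
In Theorem~\ref{t:regularity} we show that, outside a closed set of dimension at most
$d-1-\delta$, the function $u$ locally takes at most two values. For $\varphi\equiv1$ the
jump set is then an analytic minimal hypersurface off a set of the same size.
Corollaries~\ref{c:dirichlet} and~\ref{c:currents} give strong solutions of the Dirichlet
problem and the corresponding statements for currents.

A related argument is the proof of the Poincar\'e inequality in $SBV$ with Orlicz growth by
Almi, Reggiani and Solombrino~\cite[Section~5]{ARS}, which develops an idea of~\cite{DGCL}.
They cut the range of $u$ into slabs, apply the coarea formula in each slab, and absorb the
jump part by the relative isoperimetric inequality. The outcome is an estimate on the
distribution function of $u$, which needs no homogeneity of the integrand. Our proof resembles this
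scheme: we work slab by slab on the distribution of the values, and we close the estimate
by isoperimetry. In \cite{ARS}, however, the area of $J_u$ is assumed to be small, while
here it is the unknown and is not even known to be finite.

What replaces smallness is the entropy inequality of Theorem~\ref{t:entropy}. At each
amplitude $\varepsilon$ we keep the most populated slabs of values and round all other
values at random, without bias. By concavity no jump becomes more expensive on average,
while jumps of a suitable size, comparable to $\varepsilon$, become much cheaper.
Minimality then bounds their area by the volume of the points whose slab at least doubles
in volume when it is thickened by a fixed factor. For a given point this can only happen a
logarithmic number of times. The sum over all amplitudes is therefore an entropy. By the
isoperimetric inequality, this entropy is at most the logarithm of the area we are
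estimating, and it can be absorbed.

Unbiased rounding is a standard device in combinatorial optimization~\cite{RT}, and counting
doublings is the familiar ``smaller half'' argument from the analysis of algorithms.
Theorem~\ref{t:elimination} is an elimination property in the spirit of \cite{CT,Whi96,Leo},
with the difference that it is uniform over infinitely many phases whose mutual costs have
no lower bound. The passage from porosity to a dimension bound follows \cite{Rig,MaSo}.

\subsection*{Outlook and open problems}
We do not prove that a minimizer takes locally finitely many values. Nor do we reach the
bound $d-2$ that one expects for the dimension of the singular set. The condition
$\alpha<1$ cannot be dropped (Section~\ref{s:examples}), but the borderline Read--Shockley
density $t\log(1/t)$ is left open. The rounding argument uses the order of $\R$, so it does
not cover vector-valued multiplicities or higher codimension. Finally, the closedness of
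the jump set when a bulk energy is added to \eqref{e:F} is not addressed here.

\subsection*{Plan of the paper}
Section~\ref{s:notation} fixes the notation and Section~\ref{s:main} contains the
statements. Section~\ref{s:prelim} collects preliminaries and examples. The entropy
inequality is proved in Section~\ref{s:entropy}. Theorems~\ref{t:density}
and~\ref{t:regularity} are proved in Sections~\ref{s:density} and~\ref{s:regularity}, and
the corollaries in Section~\ref{s:appl}.

\section{Notations}\label{s:notation}

We let $d\ge2$ and let $\Omega\subset\R^d$ be open. We write $B_r(x)$ for the open ball,
$B_r:=B_r(0)$, and $|E|$ for the Lebesgue measure of a subset of $\R^d$ or of $\R$. The
perimeter of $E$ in a Borel set $A$ is $P(E;A)$, and $\partial^*E$ is the reduced boundary.
Logarithms are in base $2$.

For $BV$ functions we follow \cite{AFP}. If $u\in BV_{\rm loc}(\Omega)$, then $J_u$ is its
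set of approximate jump points and $\nu_u$ is the normal. We order the traces so that
$u^-<u^+$, and set $[u]:=u^+-u^->0$. The space of \emph{pure jump functions} is
\[
\PJ(\Omega):=\{u\in BV_{\rm loc}(\Omega):\ |Du|(\Omega\setminus J_u)=0\}
=\{u\in SBV_{\rm loc}(\Omega):\ \nabla u=0\}.
\]
Its elements may have a dense jump set of infinite area, and may take uncountably many
values. A level set $E_t:=\{u=t\}$ of positive measure is called a \emph{phase}. We say
that $u$ \emph{takes the value} $t$ in $A$ if $|E_t\cap A|>0$.

The letters $C,c$ denote positive constants that may change from line to line. They depend
only on $d$ and on the numbers $\alpha,\beta,\Lambda$ introduced below.

\section{Main Results}\label{s:main}

We consider the functional \eqref{e:F} on $\PJ(\Omega)$ under the following assumptions:
\begin{itemize}
\item[(H1)] $h\colon[0,\infty)\to[0,\infty)$ is concave, $h(0)=0$ and $h(1)>0$;
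\item[(H2)] there are $0<\beta\le\alpha<1$ such that, on $(0,\infty)$, the function
$h(t)/t^\beta$ is nondecreasing and the function $h(t)/t^\alpha$ is nonincreasing;
\item[(H3)] $\varphi\colon\Omega\times\mathbb S^{d-1}\to[\Lambda^{-1},\Lambda]$ is a Borel
function, and $\varphi(x,\nu)=\varphi(x,-\nu)$.
\end{itemize}

\begin{defn}
A function $u\in\PJ(\Omega)$ is a \emph{local minimizer} if, for every open
$A\Subset\Omega$, we have $\F(u,A)<\infty$ and $\F(u,A)\le\F(v,A)$ for all
$v\in\PJ(\Omega)$ with $\{u\ne v\}\Subset A$. We set $K_u:=\Omega\cap\overline{J_u}$.
\end{defn}

\begin{thm}[Density bounds]\label{t:density}
Assume {\rm(H1)--(H3)}. There is $C=C(d,\alpha,\beta,\Lambda)$ such that every local
minimizer $u$ satisfies
\begin{equation}\label{e:density}
C^{-1}r^{d-1}\le\Ha(J_u\cap B_r(x))\le C\,r^{d-1}
\end{equation}
whenever $x\in K_u$ and $B_{2r}(x)\subset\Omega$. In particular, $K_u$ has locally finite
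$\Ha$ measure, $\Ha(K_u\setminus J_u)=0$, and $u$ is locally constant in
$\Omega\setminus K_u$.
\end{thm}

Our second result describes $K_u$. Let $\Sigma_u\subset K_u$ be the relatively closed set
of points in each neighborhood of which $u$ takes at least three values.

\begin{thm}[Partial regularity]\label{t:regularity}
Assume {\rm(H1)--(H3)}. There is $\delta=\delta(d,\alpha,\beta,\Lambda)\in(0,1)$ such that
every local minimizer $u$ has the following properties.
\begin{itemize}
\item[(i)] The Hausdorff dimension of $\Sigma_u$ is at most $d-1-\delta$.
\item[(ii)] Every point of $K_u\setminus\Sigma_u$ is the center of a ball in which $u$ takes
exactly two values. In this ball each of the two phases locally minimizes
$E\mapsto\int_{\partial^*E}\varphi(x,\nu_E)\,d\Ha$.
\item[(iii)] If $\varphi\equiv1$, then outside a relatively closed set of dimension at most
$d-1-\delta$ the set $K_u$ is an analytic minimal hypersurface, on which $[u]$ is locally
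constant.
\end{itemize}
\end{thm}

As a consequence, weak solutions of the Dirichlet problem are strong solutions.

\begin{cor}\label{c:dirichlet}
Assume {\rm(H1)--(H2)} and let $\varphi\equiv1$. Let $\Omega\Subset\Omega'$ be bounded open
sets, and let $u_0\in\PJ(\Omega')\cap L^\infty(\Omega')$ satisfy $\F(u_0,\Omega')<\infty$.
Then $\F(\cdot,\Omega')$ has a minimizer among the functions in $\PJ(\Omega')$ that equal
$u_0$ a.e.\ in $\Omega'\setminus\Omega$. Every minimizer satisfies in $\Omega$ the
conclusions of Theorems~\ref{t:density} and~\ref{t:regularity}.
\end{cor}

Finally, let $\mathcal R$ be the class of compactly supported rectifiable $(d-1)$-currents
in $\R^d$ with real multiplicities and finite mass. If $T\in\mathcal R$ is carried by the
rectifiable set $M$ with multiplicity $\theta>0$, set
$\mathbf M_h(T):=\int_Mh(\theta)\,d\Ha$.

\begin{cor}\label{c:currents}
Assume {\rm(H1)--(H2)}. Let $T\in\mathcal R$ satisfy $\mathbf M_h(T)<\infty$ and
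$\mathbf M_h(T)\le\mathbf M_h(T')$ for all $T'\in\mathcal R$ with $\partial T'=\partial T$.
Set $\Gamma:=\spt\partial T$. Then
\[
C^{-1}r^{d-1}\le\Ha(\spt T\cap B_r(x))\le Cr^{d-1}\qquad
\text{if $x\in\spt T$ and $2r\le\dist(x,\Gamma)$.}
\]
Outside a relatively closed set of dimension at most $d-1-\delta$, the set
$\spt T\setminus\Gamma$ is an analytic minimal hypersurface with locally constant
multiplicity. If $\dist(\cdot,\Gamma)^{-1}\in L^1_{\rm loc}(\R^d)$, for instance if $\Gamma$
lies in a finite union of compact $C^1$ submanifolds of dimension $d-2$, then
$\Ha(\spt T)<\infty$.
\end{cor}

\section{Preliminaries}\label{s:prelim}

Assumptions (H1)--(H3) are in force from now on, unless stated otherwise.

\subsection{Concave densities}
The function $h$ is increasing and subadditive, and
\begin{equation}\label{e:h}
\lambda^\alpha h(t)\le h(\lambda t)\le\lambda^\beta h(t)\qquad
\text{for }t\ge0,\ 0<\lambda\le1.
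\end{equation}

\begin{lem}\label{l:gain}
Let $0<\zeta\le\ell$, and let $Z\colon(0,1)\to\{0\}\cup[\ell,\infty)$ be measurable with
$\int_0^1Z\,d\tau\le\zeta$. Then
$\int_0^1h(Z)\,d\tau\le(\zeta/\ell)^{1-\alpha}h(\zeta)$.
\end{lem}

\begin{proof}
By concavity $h(Z)\le Zh(\ell)/\ell$, and by \eqref{e:h} we have
$h(\ell)\le(\ell/\zeta)^\alpha h(\zeta)$.
\end{proof}

\begin{rem}\label{r:scaling}
If $u$ is a local minimizer and $a,r>0$, $b\in\R$, then $(u(x_0+r\,\cdot)-b)/a$ is a local
minimizer for the data $h(a\,\cdot)$ and $\varphi(x_0+r\,\cdot,\cdot)$. These satisfy
(H1)--(H3) with the same $\alpha,\beta,\Lambda$.
\end{rem}

\subsection{Caccioppoli partitions and iteration lemmas}
Let $B$ be a ball. Besides the coarea formula $|Du|(A)=\int_\R P(\{u>t\};A)\,dt$, we use the
following facts.
\begin{itemize}
\item[(P1)] If $|E\cap B|\le|B|/2$, then $|E\cap B|^{1-1/d}\le C(d)P(E;B)$.
\item[(P2)] A \emph{Caccioppoli partition} of $B$ is a countable partition $(E_j)$, up to
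null sets, with $\sum_jP(E_j;B)<\infty$. Then $\Ha$-a.e.\ point of $B$ is either a point of
density one for some $E_j$, or belongs to exactly two reduced boundaries
\cite[Theorem~4.17]{AFP}.
\item[(P3)] If $u\in\PJ(B)$ and $\Ha(J_u)<\infty$, the phases of $u$ form a Caccioppoli
partition of $B$ and $\sum_tP(E_t;B)=2\Ha(J_u)$. Up to $\Ha$-null sets,
$B\cap\partial^*E_t$ is the set of points of $J_u$ at which $t$ is one of the traces.
Conversely, a bounded function that is constant on the elements of a Caccioppoli partition
belongs to $\PJ(B)$. See \cite[Theorem~4.23]{AFP}, applied to $\arctan u$.
\item[(P4)] Let $(E^n_j)_j$ be Caccioppoli partitions of $B$, ordered by nonincreasing
volume, with $\sup_n\sum_jP(E_j^n;B)<\infty$. Then there is a Caccioppoli partition $(E_j)$
such that, along a subsequence, $E^n_j\to E_j$ in measure for every $j$
\cite[Theorem~4.19]{AFP}.
\end{itemize}

\begin{lem}[{\cite[Lemmas 6.1 and 7.1]{Giu}}]\label{l:iter}
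{\rm(a)} Let $f\ge0$ be bounded on $[a,b]$, with $f(r)\le\frac12f(R)+A(R-r)^{-2}$ for
$a\le r<R\le b$. Then $f(a)\le c_0A(b-a)^{-2}$, where $c_0$ is an absolute constant.

{\rm(b)} Let $A,\sigma>0$ and $0\le y_{j+1}\le A\,2^jy_j^{1+\sigma}$ for $j\ge0$. If
$y_0\le A^{-1/\sigma}2^{-1/\sigma^2}$, then $y_j\to0$.
\end{lem}

\subsection{Unbiased rounding}
We call $Y\subset\R$ \emph{$\ell$-admissible} if it is a locally finite union of compact
intervals, possibly reduced to points, and the components of $\R\setminus Y$ have length at
most $\ell$. These components are the \emph{gaps} of $Y$. Given $\tau\in(0,1)$, the
\emph{threshold} of a gap $(y,y')$ is the point $y+\tau(y'-y)$. Define
$\Psi_\tau\colon\R\to\R$ by $\Psi_\tau(t):=t$ on $Y$ and, on a gap $(y,y')$, by
\[
\Psi_\tau(t):=\begin{cases}y&\text{if }t\le y+\tau(y'-y),\\ y'&\text{otherwise.}\end{cases}
\]
Then $\Psi_\tau$ is nondecreasing, $|\Psi_\tau(t)-t|\le\ell$, and
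$\int_0^1\Psi_\tau(t)\,d\tau=t$. For $s<t$ we have
\begin{equation}\label{e:Z}
\Psi_\tau(t)-\Psi_\tau(s)=|Y\cap(s,t)|+Z_\tau(s,t),\qquad\int_0^1Z_\tau(s,t)\,d\tau\le t-s,
\end{equation}
where $Z_\tau(s,t)$ is the total length of the gaps whose threshold lies in $[s,t)$.

\begin{lem}\label{l:round}
Let $u\in\PJ(\Omega)$. For a.e.\ $\tau$ the function $\Psi_\tau(u)$ belongs to
$\PJ(\Omega)$, its derivative is concentrated on $J_u$, and its traces are
$\Psi_\tau(u^\pm)$ at $\Ha$-a.e.\ point of $J_u$.
\end{lem}

\begin{proof}
Fix a ball $B\Subset\Omega$. We have
$\Psi_\tau(u)-\Psi_\tau(0)=\int_\R(\chi_{\{u>t\}}-\chi_{\{0>t\}})\,d\Psi_\tau(t)$, and the
average in $\tau$ of the measures $d\Psi_\tau$ is the Lebesgue measure. By the coarea
formula, for every Borel set $A\subset B$,
\[
\int_0^1\!\int_\R P(\{u>t\};A)\,d\Psi_\tau(t)\,d\tau=|Du|(A).
\]
Choose $A=B$ and $A=B\setminus J_u$. For a.e.\ $\tau$ we obtain $\Psi_\tau(u)\in BV(B)$,
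with derivative concentrated on $J_u$. As $J_u$ is $\sigma$-finite with respect to $\Ha$,
this derivative has neither an absolutely continuous nor a Cantor part.

For a fixed $x\in J_u$, each of $u^\pm(x)$ is a threshold for at most one $\tau$. By
Fubini's theorem, for a.e.\ $\tau$ the map $\Psi_\tau$ is continuous at $u^\pm(x)$ for
$\Ha$-a.e.\ $x\in J_u$. This gives the traces.
\end{proof}

\subsection{Examples}\label{s:examples}
\begin{itemize}
\item[(I)] \textbf{Powers.} The functions $t^\alpha$ and $t^\beta+t^\alpha$, with
$0<\beta\le\alpha<1$, satisfy (H1)--(H2).
\item[(II)] \textbf{Conditions at the origin only.} Let $h$ be concave and strictly
increasing with $h(0)=0$, and let $h'$ be its right derivative. Suppose that
\[
0<\liminf_{t\to0}\frac{th'(t)}{h(t)}\le\limsup_{t\to0}\frac{th'(t)}{h(t)}<1 .
\]
Examples are $t^\alpha+t$ and $1-e^{-t^\alpha}$. Then the theorems apply to every
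\emph{bounded} local minimizer $u$, with constants depending on $h$ and on a bound $M>0$
for the oscillation of $u$. Indeed, $th'/h$ stays in a compact subset of $(0,1)$ on
$(0,M]$. Redefine $h(t)$ for $t>M$ as $h(M)(t/M)^\gamma$, with $\gamma:=Mh'(M)/h(M)$. The
new function satisfies (H1)--(H2), and $u$ is still a local minimizer because competitors
can be truncated.
\item[(III)] \textbf{The linear case.} Let $h(t)=t$ and $\varphi\equiv1$. Let
$u(x)=w(x_1)$, where $w$ is a nondecreasing pure jump function with a dense set of jumps.
Then $u$ is a local minimizer, calibrated by the constant field $e_1$, and $K_u=\Omega$.
So Theorem~\ref{t:density} fails for $\alpha=1$.
\end{itemize}

\section{An entropy inequality for the jump set}\label{s:entropy}

In this section $u$ is a local minimizer, $B_2\subset\Omega$ and
$\frac12\le r<R\le\frac32$. We denote by $\pi$ the distribution of the values of $u$ in
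$B_R$, and by $m_k$ the volume of a slab:
\[
\pi(I):=|B_R\cap\{u\in I\}|,\qquad m_k(t):=\pi([t-2^{-k},t+2^{-k}]),\quad k\in\Z.
\]
We fix first $\kappa\ge4$ and then $L\in\N$, depending only on $\alpha$ and $\beta$, such
that $2^{L-1}-4>2\kappa$ and
\begin{equation}\label{e:kappa}
\Big(\frac4\kappa\Big)^\beta\le\frac14,\qquad
\Big(\frac{2\kappa}{2^{L-1}-4}\Big)^{1-\alpha}\le\frac14 .
\end{equation}
For $k\in\Z$ we set
\[
J^k:=\{x\in J_u:\ \kappa2^{-k}<[u](x)\le2\kappa2^{-k}\},\qquad
D_k:=\{t\in\R:\ m_{k-L}(t)\ge2m_k(t)\}.
\]
The sets $J^k$ form a partition of $J_u$.

\begin{thm}[Entropy inequality]\label{t:entropy}
For every $k\in\Z$,
\begin{equation}\label{e:level}
\Ha(J^k\cap B_r)\le\frac{C}{R-r}\,\pi(D_k).
\end{equation}
For every $n\in\Z$ and every $t$ with $m_n(t)>0$,
\begin{equation}\label{e:count}
\#\{k\le n:\ t\in D_k\}\le L\log\frac{|B_R|}{m_n(t)}.
\end{equation}
Consequently,
\begin{equation}\label{e:entropy}
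\sum_{k\le n}\Ha(J^k\cap B_r)\le\frac C{R-r}\int_{B_R}\log\frac{|B_R|}{m_n(u(x))}\,dx.
\end{equation}
\end{thm}

The proof is given in Subsection~\ref{s:proofentropy}, after two lemmas.

\subsection{Comparison with rounded functions}
For an admissible set $Y$ and $s<t$, the average saving on a jump from $s$ to $t$ is
\[
G_Y(s,t):=h(t-s)-\int_0^1h\big(\Psi_\tau(t)-\Psi_\tau(s)\big)\,d\tau.
\]
The argument of $h$ in the integral is nonnegative and has mean $t-s$. Hence Jensen's
inequality gives $G_Y\ge0$. This sign allows us to disregard the jumps of all other sizes.

\begin{lem}\label{l:compare}
If $Y$ is $\ell$-admissible, then
\[
\int_{J_u\cap B_r}G_Y(u^-,u^+)\,d\Ha\le\frac{\Lambda^2h(\ell)}{R-r}\,\pi(\R\setminus Y).
\]
\end{lem}

\begin{proof}
Fix a Borel representative of $u$. For a.e.\ $(\tau,\rho)\in(0,1)\times(r,R)$ the conclusion
of Lemma~\ref{l:round} holds, and the inner and outer traces of $u$ and $\Psi_\tau(u)$ on
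$\partial B_\rho$ agree $\Ha$-a.e.\ with the values of these functions. The function equal to
$\Psi_\tau(u)$ in $B_\rho$ and to $u$ elsewhere belongs to $\PJ(\Omega)$. Its jump on
$\partial B_\rho$ is at most $\ell$, and vanishes where $u\in Y$. By minimality,
\[
\int_{J_u\cap B_\rho}\varphi(x,\nu_u)\Big(h([u])-h\big(\Psi_\tau(u^+)-\Psi_\tau(u^-)\big)\Big)d\Ha
\le\Lambda h(\ell)\,\Ha(\partial B_\rho\cap\{u\notin Y\}).
\]
Integrate in $\tau$, use $G_Y\ge0$ and $\varphi\ge\Lambda^{-1}$, and average over
$\rho\in(r,R)$.
\end{proof}

The next lemma selects the slabs that will be left unchanged.

\begin{lem}\label{l:select}
Let $k\in\Z$, $\varepsilon:=2^{-k}$ and $a:=2^{L-1}\varepsilon$. There is a $2a$-admissible
set $Y$ whose components have length $4\varepsilon$, whose gaps have length at least
$a-4\varepsilon$, and such that $\pi(\R\setminus Y)\le\pi(D_k)$.
\end{lem}

\begin{proof}
The function $m_k$ is upper semicontinuous and tends to $0$ at infinity. So it attains its
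maximum on every closed set on which it does not vanish identically. Let $c_1$ maximize
$m_k$ on $\R$. Inductively, let $c_{i+1}$ maximize $m_k$ on
\[
\{t:\ |t-c_l|\ge a\ \text{ for all }l\le i\},
\]
and stop if $m_k$ vanishes on this set. The intervals $[c_i-\varepsilon,c_i+\varepsilon]$
are disjoint, so $m_k(c_i)\to0$ if the process does not stop.

Let $m_k(t)>0$. In both cases there is a first index $i$ with $|t-c_i|<a$. The point $t$ was
available when $c_i$ was chosen, so $m_k(c_i)\ge m_k(t)$.

Extend $\{c_i\}$ to a maximal set $\mathcal C\subset\R$ of points with mutual distances at
least $a$. Consecutive points of $\mathcal C$ are at distance between $a$ and $2a$. Set
\[
Y:=\bigcup_{c\in\mathcal C}[c-2\varepsilon,c+2\varepsilon].
\]
Let $t\notin Y$ with $m_k(t)>0$, and let $c_i$ be as above. The intervals
$[t-\varepsilon,t+\varepsilon]$ and $[c_i-\varepsilon,c_i+\varepsilon]$ are disjoint and
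contained in $[t-2a,t+2a]$. Since $2a=2^{-(k-L)}$, we get
$m_{k-L}(t)\ge m_k(t)+m_k(c_i)\ge2m_k(t)$, that is, $t\in D_k$. Finally, $m_k>0$ holds
$\pi$-almost everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{t:entropy}}\label{s:proofentropy}
Take $\varepsilon$, $a$ and $Y$ as in Lemma~\ref{l:select}. Let $s<t$ be such that
$\zeta:=t-s\in(\kappa\varepsilon,2\kappa\varepsilon]$. The interval $(s,t)$ is shorter than
every gap, so it meets at most one component of $Y$ and $|Y\cap(s,t)|\le4\varepsilon$.
Moreover $Z_\tau(s,t)\in\{0\}\cup[a-4\varepsilon,\infty)$. By \eqref{e:Z}, subadditivity,
Lemma~\ref{l:gain}, \eqref{e:h} and \eqref{e:kappa},
\[
\int_0^1h\big(\Psi_\tau(t)-\Psi_\tau(s)\big)\,d\tau
\le h(4\varepsilon)+\Big(\frac\zeta{a-4\varepsilon}\Big)^{1-\alpha}h(\zeta)\le\frac12h(\zeta).
\]
Thus $G_Y(u^-,u^+)\ge\frac12h(\kappa\varepsilon)$ on $J^k$. Since
$h(2a)\le2^Lh(\kappa\varepsilon)$, Lemmas~\ref{l:compare} and~\ref{l:select} give
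\eqref{e:level}.

To prove \eqref{e:count}, let $k_1<\dots<k_p\le n$ be congruent modulo $L$, with
$t\in D_{k_i}$ for all $i$. The sequence $k\mapsto m_k(t)$ is nonincreasing and bounded by
$|B_R|$. Hence $m_{k_1}(t)\le|B_R|/2$ and
$m_{k_i}(t)\le\frac12m_{k_i-L}(t)\le\frac12m_{k_{i-1}}(t)$ for $i\ge2$. It follows that
$m_n(t)\le2^{-p}|B_R|$. Summing over the $L$ residue classes gives \eqref{e:count}.

Inequality \eqref{e:entropy} follows by summing \eqref{e:level} and integrating
\eqref{e:count} with respect to $\pi$.\qed

\section{Density bounds}\label{s:density}

\subsection{The upper bound}
We first absorb the entropy by means of the isoperimetric inequality.

\begin{prop}\label{p:upper}
If $u$ is a local minimizer and $B_2\subset\Omega$, then $\Ha(J_u\cap B_1)\le C$.
\end{prop}

\begin{proof}
For $n\in\N$ and $\rho\le\frac32$ set
\[
A_n(\rho):=\int_{J_u\cap B_\rho}\min\{1,2^n[u]\}\,d\Ha\le2^n|Du|(B_{3/2})<\infty .
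\]
Let $1\le r<R\le\frac32$. For $k>n$ the integrand is at most $2\kappa2^{n-k}$ on $J^k$, and
\eqref{e:level} gives $\Ha(J^k\cap B_r)\le C/(R-r)$. Together with \eqref{e:entropy}, this
yields
\begin{equation}\label{e:up1}
A_n(r)\le\frac C{R-r}\Big(1+\int_{B_R}\log\frac{|B_R|}{m_n(u)}\,dx\Big).
\end{equation}

Consider the rounding maps associated with $Y=2^{-n}\Z$. The set of $\tau$ for which
$\Psi_\tau(s)\ne\Psi_\tau(t)$ has measure $\min\{1,2^n|t-s|\}$. By Lemma~\ref{l:round} we
can therefore choose $\tau$ such that $\Psi_\tau(u)\in\PJ(\Omega)$ and
$\Ha(J_{\Psi_\tau(u)}\cap B_R)\le A_n(R)$.

Let $(F_j)$ be the phases of $\Psi_\tau(u)$ in $B_R$, and let $p_j:=|F_j|/|B_R|$. All but at
most one of the $p_j$ are at most $\frac12$. By (P1) and (P3),
\[
\sum_jp_j^{1-1/d}\le1+C\sum_jP(F_j;B_R)\le1+CA_n(R).
\]
On $F_j$ the values of $u$ lie in an interval of length $2^{-n}$, so $m_n(u)\ge|F_j|$ there.
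By Jensen's inequality,
\[
\frac1{|B_R|}\int_{B_R}\log\frac{|B_R|}{m_n(u)}\,dx\le d\sum_jp_j\log p_j^{-1/d}
\le d\log\sum_jp_j^{1-1/d}\le d\log\big(1+CA_n(R)\big).
\]
Insert this in \eqref{e:up1}, and use $\log(1+y)\le C\sqrt y$ and Young's inequality. We
obtain
\[
A_n(r)\le\frac12A_n(R)+\frac C{(R-r)^2}.
\]
Lemma~\ref{l:iter}(a) gives $A_n(1)\le C$, with $C$ independent of $n$. We conclude by
monotone convergence as $n\to\infty$.
\end{proof}

By Proposition~\ref{p:upper}, Remark~\ref{r:scaling} and (P3), the phases of a local
minimizer form a Caccioppoli partition of every ball compactly contained in $\Omega$.

\subsection{Elimination of small phases}
The case of one value in the next theorem gives the lower density bound. The case of two
values will give partial regularity.

\begin{thm}\label{t:elimination}
There is $\eta=\eta(d,\alpha,\beta,\Lambda)>0$ with the following property. Let $u$ be a
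local minimizer with $B_2\subset\Omega$. Let $V\subset\R$ have one or two elements, and set
$W:=\{u\notin V\}$. If
\begin{equation}\label{e:elim}
|W\cap B_1|\le\eta\qquad\text{and}\qquad|W\cap B_1|<|E_b\cap B_{1/2}|\quad
\text{for every }b\in V,
\end{equation}
then $|W\cap B_{1/2}|=0$.
\end{thm}

\begin{proof}
By Remark~\ref{r:scaling} we may assume $V=\{0\}$ or $V=\{0,1\}$. Define
\[
J^*:=\{x\in J_u:\ u^-(x)\notin V\text{ or }u^+(x)\notin V\},\qquad Q(\rho):=\Ha(J^*\cap B_\rho).
\]
Let $\frac12\le r<R\le1$. We use the notation of Section~\ref{s:entropy}, and set
\[
v_t:=|E_t\cap B_R|,\qquad S(R):=\sum_{t\notin V}v_t\Big(1+\log\frac{|B_R|}{v_t}\Big),
\]
the sum being over the values taken in $B_R$. Note that $|W\cap B_R|\le S(R)$. In the first
three steps we prove
\begin{equation}\label{e:claim}
Q(r)\le\frac C{R-r}\,S(R).
\end{equation}

\smallskip
\noindent\textbf{Step 1: very small and very large jumps.}
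By \eqref{e:elim}, $\pi(\{b\})>\pi(\R\setminus V)$ for $b\in V$. Hence $b\notin D_k$
whenever the intervals of radii $2^{-k}$ and $2^{L-k}$ centered at $b$ contain the same
elements of $V$. This is the case for all $k$ if $V=\{0\}$, and for all
$k\notin\{1,\dots,L\}$ if $V=\{0,1\}$. For these $k$ we have $\pi(D_k)=\pi(D_k\setminus V)$.

Since $m_n(t)\ge v_t$ for every $n$, inequality \eqref{e:count} gives
$\sum_{k\in\Z}\pi(D_k\setminus V)\le LS(R)$. By \eqref{e:level}, this proves \eqref{e:claim}
if $V=\{0\}$. If $V=\{0,1\}$, which we assume in Steps 2 and 3, it gives
\begin{equation}\label{e:step1}
\Ha\big(J_u\cap B_r\cap\{[u]\notin(\kappa2^{-L},\kappa]\}\big)\le\frac C{R-r}\,S(R).
\end{equation}

\smallskip
\noindent\textbf{Step 2: intermediate jumps.}
Fix $M=M(\alpha,\beta)>\kappa+1$ with $(\kappa/(M-1))^{1-\alpha}\le\frac12$, and let
$Y:=\{1\}\cup M\Z$. This set is $M$-admissible and $|Y|=0$. One of its gaps is $(0,1)$, and
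the others have length at least $M-1$. Let $s<t$ and $\zeta:=t-s$. By \eqref{e:Z} and
Lemma~\ref{l:gain}:
\begin{itemize}
\item if $\zeta\le\frac12$, then $Z_\tau(s,t)\in\{0\}\cup[1,\infty)$, so
$G_Y(s,t)\ge(1-2^{\alpha-1})h(\zeta)$;
\item if $\zeta\le\kappa$ and either $t\le0$ or $s\ge1$, then
$Z_\tau(s,t)\in\{0\}\cup[M-1,\infty)$, so $G_Y(s,t)\ge\frac12h(\zeta)$.
\end{itemize}
We have $\pi(\R\setminus Y)\le|W\cap B_R|$ and $h(M)\le Ch(\kappa2^{-L})$. Thus
Lemma~\ref{l:compare} bounds by $CS(R)/(R-r)$ the area in $B_r$ of the jumps of these two
types with $\zeta>\kappa2^{-L}$. Set
\[
J^\flat:=\{x\in J^*:\ \tfrac12<[u](x)\le\kappa,\ u^+(x)>0,\ u^-(x)<1\}.
\]
Combining the last bound with \eqref{e:step1}, we obtain
\begin{equation}\label{e:step2}
\Ha\big((J^*\setminus J^\flat)\cap B_r\big)\le\frac C{R-r}\,S(R).
\end{equation}

\smallskip
\noindent\textbf{Step 3: the remaining jumps.}
Let $I:=[-\kappa,\kappa+1]$. On $J^\flat$ both traces of $u$ lie in $I$. For $i\in\{0,1\}$
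let $u_i:=i$ on $\{u\in I\setminus V\}$ and $u_i:=u$ elsewhere. The function $u_i-u$ is
bounded and constant on each phase of $u$. By (P2) and (P3), $u_i\in\PJ(B_1)$, its jump set
is contained in $J_u$ up to a null set, and its traces are obtained from those of $u$ by the
same substitution. We write $[u_i]\ge0$ for the size of its jump. There are three cases.
\begin{itemize}
\item On $J_u\setminus J^*$ we have $[u_i]=[u]$.
\item On $J^*\setminus J^\flat$ each trace moves by at most $|I|$, so
$h([u_i])\le h([u])+h(2|I|)$.
\item On $J^\flat$ at most one trace of $u$ belongs to $V$, and every trace not in $V$ is
replaced by $i$. Hence $h([u_0])+h([u_1])\le h(1)$, whereas
$2h([u])\ge2h(\frac12)\ge2^{1-\alpha}h(1)$.
\end{itemize}
For a.e.\ $\rho\in(r,R)$, compare $u$ with the function equal to $u_i$ in $B_\rho$ and to $u$
elsewhere. The jump created on $\partial B_\rho$ is at most $|I|$ and vanishes outside $W$.
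Add the two resulting inequalities and divide by $h(1)$. Using (H3), we get
\[
\Lambda^{-1}(2^{1-\alpha}-1)\,\Ha(J^\flat\cap B_\rho)
\le C\,\Ha\big((J^*\setminus J^\flat)\cap B_\rho\big)+C\,\Ha(W\cap\partial B_\rho).
\]
Average over $\rho\in(r,\frac{r+R}2)$, and apply \eqref{e:step2} with $\frac{r+R}2$ in place
of $r$. This proves \eqref{e:claim}.

\smallskip
\noindent\textbf{Step 4: conclusion.}
By \eqref{e:elim}, $v_t\le|B_R|/2$ for $t\notin V$. So (P1) and (P3) give
\begin{equation}\label{e:iso}
\sum_{t\notin V}v_t^{1-1/d}\le C\sum_{t\notin V}P(E_t;B_R)\le CQ(R).
\end{equation}
Moreover $S(R)\le C\sum_{t\notin V}v_t^{1-1/(2d)}$. We estimate this sum in two ways. With
$\sigma:=1/(2d-2)$ we have $1-\frac1{2d}=(1-\frac1d)(1+\sigma)$, so \eqref{e:iso} yields
$S(R)\le CQ(R)^{1+\sigma}$. By the Cauchy--Schwarz inequality, \eqref{e:iso} and
Proposition~\ref{p:upper}, we also have
\[
S(1)\le C|W\cap B_1|^{1/2}Q(1)^{1/2}\le C\eta^{1/2}.
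\]
Let $r_j:=\frac12+2^{-j-2}$. From \eqref{e:claim} we infer
\[
Q(r_0)\le C\eta^{1/2},\qquad Q(r_{j+1})\le C\,2^jQ(r_j)^{1+\sigma}.
\]
If $\eta$ is small enough, Lemma~\ref{l:iter}(b) gives $Q(\frac12)=0$. Inequality
\eqref{e:iso} holds also for $R=\frac12$, and shows that $|W\cap B_{1/2}|=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:density}}
By Remark~\ref{r:scaling} it suffices to prove \eqref{e:density} for $x=0$ and $r=1$. The
upper bound is Proposition~\ref{p:upper}.

For the lower bound, let $E_b$ be a phase of largest volume in $B_1$. Every other phase
fills at most half of $B_1$. By (P1) and (P3),
\[
|B_1\setminus E_b|\le C\sum_{t\ne b}P(E_t;B_1)^{\frac d{d-1}}\le C\,\Ha(J_u\cap B_1)^{\frac d{d-1}}.
\]
If $\Ha(J_u\cap B_1)$ is smaller than a suitable constant, then \eqref{e:elim} holds with
$V=\{b\}$. Theorem~\ref{t:elimination} shows that $u$ is constant in $B_{1/2}$, which
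contradicts $0\in K_u$. This proves \eqref{e:density}.

The restriction of $\Ha$ to $J_u$ is a Radon measure in $\Omega$. Its $(d-1)$-dimensional
density vanishes at $\Ha$-a.e.\ point outside $J_u$ \cite[Theorem~2.56]{AFP}. The lower
bound thus gives $\Ha(K_u\setminus J_u)=0$. Finally, $Du=0$ in the open set
$\Omega\setminus K_u$.\qed

\section{Partial regularity}\label{s:regularity}

The dimension bound rests on the porosity of $\Sigma_u$ inside $K_u$.

\begin{lem}\label{l:porous}
There is $\lambda=\lambda(d,\alpha,\beta,\Lambda)\in(0,1)$ with the following property. If
$u$ is a local minimizer, $x\in K_u$ and $B_{2r}(x)\subset\Omega$, then there is
$y\in K_u\cap B_r(x)$ with $B_{\lambda r}(y)\cap\Sigma_u=\emptyset$.
\end{lem}

\begin{proof}
Suppose not. After scaling, there are local minimizers $u_n$ in $B_2$, for data
$h_n,\varphi_n$ with the same $\alpha,\beta,\Lambda$, such that $0\in K_{u_n}$ and
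\begin{equation}\label{e:contra}
B_{1/n}(z)\cap\Sigma_{u_n}\ne\emptyset\qquad\text{for every }z\in K_{u_n}\cap B_1 .
\end{equation}
Let $(E^n_j)_j$ be the phases of $u_n$ in $B_1$, ordered by volume. By
Proposition~\ref{p:upper}, (P3) and (P4), a subsequence converges to a Caccioppoli partition
$(E_j)$ of $B_1$. Note that only the partitions converge; nothing is claimed about the
values or the energies.

No $E_j$ has full measure in $B_1$. Otherwise Theorem~\ref{t:elimination}, with one value,
would make $u_n$ constant in $B_{1/2}$ for large $n$. By (P1) and (P2) there are therefore
$i\ne j$ and $y\in B_1\cap\partial^*E_i\cap\partial^*E_j$. Both sets have density $\frac12$
at $y$. So we can fix $\rho>0$ with $B_{2\rho}(y)\subset B_1$ and
\[
|B_\rho(y)\setminus(E_i\cup E_j)|<
\min\big\{\eta\rho^d,\ |E_i\cap B_{\rho/4}(y)|,\ |E_j\cap B_{\rho/4}(y)|\big\}.
\]
For large $n$ the same inequality holds for $E_i^n$ and $E_j^n$. By
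Theorem~\ref{t:elimination}, rescaled to $B_\rho(y)$, the function $u_n$ takes only two
values in $B_{\rho/2}(y)$. It takes both of them in $B_{\rho/4}(y)$, so there is
$z\in K_{u_n}\cap B_{\rho/4}(y)$. Then $B_{\rho/4}(z)\cap\Sigma_{u_n}=\emptyset$, which
contradicts \eqref{e:contra} when $1/n<\rho/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:regularity}]
(i) Let $\Sigma'\subset\Sigma_u$ be compact, and let $\rho>0$ be such that
$B_{4\rho}(x)\subset\Omega$ for all $x\in\Sigma'$. Set
\[
N_\rho:=\{z\in K_u:\ \dist(z,\Sigma')<\rho\}.
\]
Let $x_1,\dots,x_q$ be a maximal subset of $\Sigma'$ with mutual distances at least $\rho$.
The balls $B_{2\rho}(x_l)$ cover $N_\rho$, so $\Ha(N_\rho)\le Cq\rho^{d-1}$ by
Theorem~\ref{t:density}.

Lemma~\ref{l:porous} gives points $y_l\in K_u\cap B_{\rho/4}(x_l)$ with
$B_{\lambda\rho/4}(y_l)\cap\Sigma_u=\emptyset$. The sets $K_u\cap B_{\lambda\rho/8}(y_l)$ are
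pairwise disjoint and contained in $N_\rho\setminus N_{\lambda\rho/8}$. By the lower density
bound,
\begin{equation}\label{e:decay}
\Ha(N_\rho\setminus N_{\lambda\rho/8})\ge c\,q\rho^{d-1}\ge c\,\Ha(N_\rho).
\end{equation}
Thus $\Ha(N_{\lambda\rho/8})\le(1-c)\Ha(N_\rho)$. Iterating, we find $\delta\in(0,1)$,
depending only on $d,\alpha,\beta,\Lambda$, such that $\Ha(N_\rho)=O(\rho^\delta)$ as
$\rho\to0$. The first inequality in \eqref{e:decay} now gives $q=O(\rho^{-(d-1-\delta)})$.
Since the balls $B_\rho(x_l)$ cover $\Sigma'$, this set has dimension at most $d-1-\delta$.
The set $\Sigma_u$ is a countable union of compact sets, so (i) follows.

(ii) Let $x\in K_u\setminus\Sigma_u$. In some ball $B\Subset\Omega$ centered at $x$ the
function $u$ takes at most two values. It takes exactly two, say $b_1<b_2$, because
$x\in K_u$. Let $E$ be a set of finite perimeter in $B$ that differs from $E_{b_2}\cap B$ in
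a compact subset of $B$. The function equal to $b_1+(b_2-b_1)\chi_E$ in $B$ and to $u$
elsewhere is a competitor. Its energy in $B$ is
$h(b_2-b_1)\int_{B\cap\partial^*E}\varphi(\cdot,\nu_E)\,d\Ha$. This proves (ii) for
$E_{b_2}$, and the argument for $E_{b_1}$ is the same.

(iii) If $\varphi\equiv1$, then by (ii) the set $K_u\setminus\Sigma_u$ is locally the boundary
of a perimeter minimizer. Such a boundary is an analytic minimal hypersurface outside a
closed set of dimension at most $d-8$, which is empty if $d\le7$
\cite[Chapters 27 and 28]{Mag}. Together with (i), this gives (iii).
\end{proof}

\section{The Dirichlet problem and minimizing currents}\label{s:appl}

\begin{proof}[Proof of Corollary~\ref{c:dirichlet}]
Truncation does not increase $\F$, so there is a minimizing sequence bounded by
$\|u_0\|_{L^\infty}$. The function $h$ is concave and increasing, and $h(t)/t\to\infty$ as
$t\to0$. By Ambrosio's closure and compactness theorems \cite[Theorems 4.7 and 4.8]{AFP}, a
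subsequence converges in $L^1(\Omega')$ to some $u\in SBV(\Omega')$, the approximate
gradients converge weakly, and $\F(\cdot,\Omega')$ is lower semicontinuous along it. Hence
$\nabla u=0$ and $u$ is a minimizer. Every minimizer is a local minimizer in $\Omega$, so
Theorems~\ref{t:density} and~\ref{t:regularity} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:currents}]
Let $B$ be a ball that does not meet $\Gamma$. In $B$ the current $T$ has finite mass and no
boundary. It is therefore the boundary of the $d$-current defined by some $u\in BV(B)$, and
$|Du|$ is the restriction of $\theta\,\Ha$ to $M\cap B$. As $M$ is $\sigma$-finite with
respect to $\Ha$, we have $u\in\PJ(B)$. Moreover $J_u=M\cap B$ and $[u]=\theta$ up to null
sets, and $K_u=\spt T\cap B$.

If $v\in\PJ(B)$ and $\{u\ne v\}\Subset B$, adding to $T$ the boundary of the $d$-current
defined by $v-u$ gives a competitor $T'\in\mathcal R$. So $u$ is a local minimizer in $B$
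with $\varphi\equiv1$. The local statements now follow from Theorems~\ref{t:density}
and~\ref{t:regularity}.

Suppose that $\dist(\cdot,\Gamma)^{-1}$ is locally integrable. Then
$|\{\dist(\cdot,\Gamma)<\rho\}|=o(\rho)$, so $\Ha(\Gamma)=0$. By Vitali's covering lemma,
$\spt T\setminus\Gamma$ is covered by balls $B_{r_l}(x_l)$ with $x_l\in\spt T$ and
$r_l=\dist(x_l,\Gamma)/4$, such that the balls $B_{r_l/5}(x_l)$ are disjoint. All these balls
lie in a bounded set $U$, and
\[
\Ha(\spt T)\le C\sum_lr_l^{d-1}\le C\int_U\frac{dx}{\dist(x,\Gamma)}<\infty .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold},
Ann. of Math. 95 (1972), 417--491.

\bibitem{ARS} S.~Almi, D.~Reggiani and F.~Solombrino, \emph{Lower semicontinuity and
relaxation for free discontinuity functionals with non-standard growth},
arXiv preprint, January 2023.

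\bibitem{AX} E.~Alvarado and Q.~Xia, \emph{Partial Plateau's problem with $H$-mass},
arXiv:2305.05730.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of Bounded Variation and
Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{BCM} M.~Bernot, V.~Caselles and J.-M. Morel, \emph{Optimal Transportation Networks},
Lecture Notes in Math. 1955, Springer, 2009.

\bibitem{CDMS} M.~Colombo, A.~De Rosa, A.~Marchese and S.~Stuvard, \emph{On the lower
semicontinuous envelope of functionals defined on polyhedral chains},
Nonlinear Anal. 163 (2017), 201--215.

\bibitem{CT} G.~Congedo and I.~Tamanini, \emph{On the existence of solutions to a problem in
multidimensional segmentation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991),
175--195.

\bibitem{DGCL} E.~De Giorgi, M.~Carriero and A.~Leaci, \emph{Existence theorem for a minimum
problem with free discontinuity set}, Arch. Rational Mech. Anal. 108 (1989), 195--218.

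\bibitem{DPH} T.~De Pauw and R.~Hardt, \emph{Size minimization and approximating problems},
Calc. Var. Partial Differential Equations 17 (2003), 405--442.

\bibitem{DPZ} T.~De Pauw and R.~Z\"ust, \emph{Partial regularity of almost minimizing
rectifiable $G$ chains in Hilbert space}, Amer. J. Math. 141 (2019).

\bibitem{FLS} M.~Friedrich, C.~Labourie and K.~Stinson, \emph{Strong existence for free
discontinuity problems in linear elasticity}, arXiv:2402.09396.

\bibitem{Gil} E.~N. Gilbert, \emph{Minimum cost communication networks},
Bell System Tech. J. 46 (1967), 2209--2227.

\bibitem{Giu} E.~Giusti, \emph{Direct Methods in the Calculus of Variations},
World Scientific, 2003.

\bibitem{Leo} G.~P. Leonardi, \emph{Infiltrations in immiscible fluids systems},
Proc. Roy. Soc. Edinburgh Sect. A 131 (2001), 425--436.

\bibitem{LSSV} C.~Leone, G.~Scilla, F.~Solombrino and A.~Verde, \emph{Strong existence for
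free-discontinuity problems with non-standard growth}, arXiv:2405.06625.

\bibitem{MaSo} F.~Maddalena and S.~Solimini, \emph{Regularity properties of free
discontinuity sets}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 18 (2001), 675--685.

\bibitem{Mag} F.~Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems},
Cambridge University Press, 2012.

\bibitem{MT} U.~Massari and I.~Tamanini, \emph{On the finiteness of optimal partitions},
Ann. Univ. Ferrara Sez. VII 39 (1993), 167--185.

\bibitem{MS} J.-M. Morel and F.~Santambrogio, \emph{The regularity of optimal irrigation
patterns}, Arch. Ration. Mech. Anal. 195 (2010), 499--531.

\bibitem{RT} P.~Raghavan and C.~D. Thompson, \emph{Randomized rounding: a technique for
provably good algorithms and algorithmic proofs}, Combinatorica 7 (1987), 365--374.

\bibitem{Rig} S.~Rigot, \emph{Big pieces of $C^{1,\alpha}$-graphs for minimizers of the
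Mumford--Shah functional}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 29 (2000), 329--349.

\bibitem{Whi96} B.~White, \emph{Existence of least-energy configurations of immiscible
fluids}, J. Geom. Anal. 6 (1996), 151--161.

\bibitem{Whi99} B.~White, \emph{Rectifiability of flat chains},
Ann. of Math. 150 (1999), 165--184.

\bibitem{Xia03} Q.~Xia, \emph{Optimal paths related to transport problems},
Commun. Contemp. Math. 5 (2003), 251--279.

\bibitem{Xia04} Q.~Xia, \emph{Interior regularity of optimal transport paths},
Calc. Var. Partial Differential Equations 20 (2004), 283--299.

\end{thebibliography}

\end{document}
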